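# Sharp bilipschitz distortion of analytic and Lipschitz harmonic capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tolsa proved that an $L$-bilipschitz map of the plane changes analytic capacity by at most an unspecified factor $C(L)$. We show that the optimal factor is comparable to $L^2$. For the Lipschitz and $C^1$ harmonic capacities in $\mathbb R^d$ it is comparable to $L^d$. We also remove injectivity: a Lipschitz map of $\mathbb R^d$ decreases these capacities by at most a bounded factor if and only if it is regular in the sense of David and Semmes.

## 1. Introduction

Let $\gamma$ and $\alpha$ denote analytic and continuous analytic capacity. For compact $E\subset\mathbb R^{n+1}$, let $\kappa(E)=\sup|\langle\Delta f,1\rangle|$, where $f$ is $1$-Lipschitz and harmonic off $E$. Requiring also $f\in C^1$ defines $\kappa^c(E)$. Throughout, $\operatorname{Cap}$ denotes $\kappa$ or $\kappa^c$; when $n=1$ it may also denote $\gamma$ or $\alpha$.

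### Previous results

Tolsa [T3] proved that $\gamma$ and $\alpha$ are invariant, up to constants, under bilipschitz homeomorphisms of $\mathbb C$. He also proved that these maps preserve $L^2$ boundedness of the Cauchy transform. Dąbrowski and Tolsa [DT], building on [AT] and [G], proved the corresponding results for $\kappa$ and the Riesz transform in $\mathbb R^{n+1}$. These theorems concern injective maps and do not quantify the dependence on the map.

A sharp bound is known for Lebesgue measure on a line carried to a graph. Murai [M] proved that the operator with kernel $(x-y+i(A(x)-A(y)))^{-1}$ has norm at most $C(1+\|A'\|_\infty)^{1/2}$ on $L^2(\mathbb R)$. David [D] showed that this is optimal.

### New results

**Theorem 1.** *Let $E\subset\mathbb R^{n+1}$ be compact, let $0<a\le b$, and let $\varphi:E\to\mathbb R^{n+1}$ satisfy $a|x-y|\le|\varphi(x)-\varphi(y)|\le b|x-y|$. Then, with $C=C(n)$,*
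$$C^{-1}a^n\sqrt{a/b}\,\operatorname{Cap}(E)\le \operatorname{Cap}(\varphi(E))\le C\,b^n\sqrt{b/a}\,\operatorname{Cap}(E).$$
*For all $a\le b$, each inequality is optimal up to the value of $C$, even among linear maps.*

In the normalization $a=1/L$, $b=L$ of [T3], this gives the sharp estimate
$$C^{-1}L^{-2}\gamma(E)\le\gamma(\varphi(E))\le CL^2\gamma(E),$$
and the same for $\alpha$.

For $L,N\ge1$, a map is *$(L,N)$-regular* if it is $L$-Lipschitz and the preimage of every ball of radius $r$ can be covered by $N$ balls of radius $r$. It is *regular* if this holds for some $L,N$. Regular maps need not be injective.

**Theorem 2.**

(a) *If $E\subset\mathbb R^{n+1}$ is compact and $\psi:E\to\mathbb R^{n+1}$ is $(L,N)$-regular, then $\operatorname{Cap}(E)\le C(n,L,N)\operatorname{Cap}(\psi(E))$.*

(b) *For $n=1$, the best constant in (a) is comparable to $N^{3/2}L^{1/2}$.*

(c) *Conversely, if $\psi:\mathbb R^{n+1}\to\mathbb R^{n+1}$ is Lipschitz and $\operatorname{Cap}(E)\le C_0\operatorname{Cap}(\psi(E))$ for all compact $E$, then $\psi$ is regular.*

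We do not determine the best constant in (a) when $n\ge2$.

Both theorems come from estimates for measures. Fix integers $1\le n<d$. For a measure $\mu$ on $\mathbb R^d$, put
$$\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \beta_\mu(x,r)^2=\inf_P\frac1{r^{n+2}}\int_{B(x,r)}\operatorname{dist}(y,P)^2\,d\mu(y),$$
where $P$ ranges over affine $n$-planes. Write $j_\mu=\beta_\mu^2\theta_\mu$, so that $j_\mu\le\theta_\mu^2$. With $d\hat\mu(x,r)=d\mu(x)\,dr/r$, define
$$\Theta(\mu)=\sup\theta_\mu,\qquad W(\mu)=\int j_\mu\,d\hat\mu,\qquad \mathcal E(\mu)=W(\mu)+\Theta(\mu)^2\|\mu\|.$$
The energy $\mathcal E$ is monotone in $\mu$ and homogeneous of degree $3$. Let $\|\mathcal R_\mu\|$ be the supremum of the $L^2(\mu)$ norms of the truncated operators with kernel $(x-y)/|x-y|^{n+1}$.

**Theorem 3.** *Let $\psi:\operatorname{supp}\mu\to\mathbb R^d$ satisfy $|x-y|\le|\psi(x)-\psi(y)|\le L|x-y|$, and let $\sigma=\psi_\sharp\mu$.*

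(a) *If $\mu$ has compact support, then $\mathcal E(\sigma)\le C(d)\,L\,\mathcal E(\mu)$.*

(b) *If $d=n+1$ and $\mu$ is a Radon measure without atoms, then $\|\mathcal R_\sigma\|\le C(d)\sqrt L\,\|\mathcal R_\mu\|$.*

Murai's theorem is the case of (b) in which $\mu$ is Lebesgue measure on $\mathbb R$ and $\psi(x)=x+iA(x)$.

The usual square-function estimate for an $L$-Lipschitz function, Dorronsoro's theorem [Do], costs a factor $L^2$. Our main tool, Lemma 6, is a variant that costs only $L$ on cubes where the average derivative is bounded. Where the average derivative is large, the image measure has small density, and this gain makes the remaining terms summable.

Unless stated otherwise, constants depend only on the dimensions.

## 2. Results used

### Capacities and energy

Let $d=n+1$. For a Radon measure $\mu$ without atoms,
$$\|\mathcal R_\mu\|^2\approx\sup\{\mathcal E(\mu|_A)/\mu(A): A\text{ compact},\ \mu(A)>0\}.\tag{1}$$
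The bound $\gtrsim$ is [DT, Theorem 1.2] applied to $\mu|_A$. The bound $\lesssim$ is the Main Lemma of [G] combined with the nonhomogeneous $T1$ theorem. Moreover,
$$\operatorname{Cap}(E)\approx\sup\{\|\mu\|:\operatorname{supp}\mu\subset E,\ \mathcal E(\mu)\le\|\mu\|\},\tag{2}$$
where for $\alpha$ and $\kappa^c$ one also requires
$$\lim_{r\to0}\sup_x\theta_\mu(x,r)=0.\tag{3}$$

For $\gamma$ and $\alpha$, (2) follows from [T1], [T2] and the comparison of curvature with $W$ in [AT]. For $\kappa$ it is in [DT, §1]. For $\kappa^c$, [RT] gives (2) with the conditions $\Theta(\mu),\|\mathcal R_\mu\|\le1$ in place of the energy condition; the two versions agree by (1) and Chebyshev's inequality. The cited papers require the density to vanish pointwise, and Egorov's theorem gives the uniform form (3).

Regular maps preserve (3). Hence, by homogeneity, every regular $\psi:E\to\mathbb R^{n+1}$ satisfies
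$$\mathcal E(\psi_\sharp\mu)\le\Lambda\,\mathcal E(\mu)\text{ for all $\mu$ on $E$}\quad\Longrightarrow\quad \operatorname{Cap}(E)\lesssim\Lambda^{1/2}\operatorname{Cap}(\psi(E)).\tag{4}$$

### The corona decomposition

We use the decomposition of Azzam and Tolsa [AT], in the form given by Girela-Sarrión [G, §§3–5].

Let $\mu$ be compactly supported in $\mathbb R^d$ with $0<\mathcal E(\mu)<\infty$. Rescale so that $Y=\operatorname{supp}\mu$ has diameter $1$. The David–Mattila lattice consists of nested Borel partitions $\mathcal D_k$ of $Y$, $k\ge0$, with $\mathcal D_0=\{Y\}$. A cell $Q\in\mathcal D_k$ has scale $s(Q)=A_0^{-k}$, where $A_0$ is a large dimensional constant. It lies in a ball $B_Q$ with center $z_Q$ and radius between $28s(Q)$ and $Cs(Q)$.

There is a family $\mathrm{Top}$ of cells, containing the root, with the following properties. For $R\in\mathrm{Top}$, let $\mathrm{Stop}(R)$ consist of its maximal proper descendants in $\mathrm{Top}$. Let $\mathrm{Tree}(R)$ consist of $R$ and its descendants that do not lie in or below a cell of $\mathrm{Stop}(R)$. Put $\ell_R=\operatorname{diam}B_R$ and $\theta_R=\mu(R)/\ell_R^n$.

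- **(C1)** $\sum_{R\in\mathrm{Top}}\theta_R^2\mu(R)\lesssim\mathcal E(\mu)$.
- **(C2)** $\mu\{x\in R:\operatorname{dist}(x,Y\setminus R)\le t\,s(R)\}\lesssim t^{1/2}\mu(R)$ for $0<t\le1$.
- **(C3)** $\mu(1.1B_Q)\lesssim\theta_R\,s(Q)^n$ for $Q\in\mathrm{Tree}(R)$.
- **(C4)** There is a $C$-bilipschitz map $g_R:\mathbb R^n\to\mathbb R^d$ whose image $\Gamma_R$ contains $\mu$-almost all of $R\setminus\bigcup\mathrm{Stop}(R)$. For each $Q\in\mathrm{Stop}(R)$ there is a cell $\tilde Q$ between $Q$ and $R$ such that
$$B_{\tilde Q}\cap\Gamma_R\ne\varnothing,\qquad\int_{2B_{\tilde Q}\setminus Q}|y-z_Q|^{-n}\,d\mu(y)\lesssim\theta_R.$$

## 3. Four lemmas

We first put the decomposition in a form that does not mention the lattice.

**Lemma 4.** *The set $Y\times(0,\infty)$ splits into a set $\mathcal B$ and sets $\mathcal G_R\subset R\times(0,\ell_R]$, $R\in\mathrm{Top}$, such that $\int_{\mathcal B}\theta_\mu^2\,d\hat\mu\lesssim\mathcal E(\mu)$. For a dimensional constant $C_1\ge1$, every $(x,r)\in\mathcal G_R$ satisfies*
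$$Y\cap B(x,r)\subset R,\qquad \operatorname{dist}(x,\Gamma_R)\le C_1r,\qquad \mu(R\cap B(x,s))\lesssim\theta_Rs^n\quad(s\ge r).\tag{5}$$

*Proof.* Put the pairs with $r>1$ into $\mathcal B$. They contribute at most $C\|\mu\|^3\lesssim\Theta(\mu)^2\|\mu\|$.

For $r\le1$, take the cell $Q\ni x$ with $s(Q)/A_0<r\le s(Q)$, and assign $(x,r)$ to the $R$ with $Q\in\mathrm{Tree}(R)$. Since $B(x,r)\subset1.1B_Q$, (C3) gives $\theta_\mu(x,r)\lesssim\theta_R$. The same holds for all radii between $r$ and $s(R)$, which gives the last condition in (5).

Move three kinds of pairs assigned to $R$ into $\mathcal B$.

First, move those with $\operatorname{dist}(x,Y\setminus R)\le r$. By (C2) they have $\hat\mu$-measure at most $C\mu(R)$.

Second, move those with $x\in Q\in\mathrm{Stop}(R)$ and $r\le s(\tilde Q)$. These have $r>s(Q)$. By (C4), and by (C3) for the parent of $Q$,
$$\int_{s(Q)}^{s(\tilde Q)}\theta_\mu(x,r)\frac{dr}r\lesssim\int_{2B_{\tilde Q}}\frac{d\mu(y)}{(s(Q)+|y-z_Q|)^n}\lesssim\theta_R.$$

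Third, move the null set of pairs with $x\notin\Gamma_R\cup\bigcup\mathrm{Stop}(R)$.

The moved pairs contribute at most $C\theta_R^2\mu(R)$, which we sum by (C1). The remaining pairs form $\mathcal G_R$ and satisfy (5). ∎

The next lemma adapts the construction in [T3, §8.4].

**Lemma 5.** *Let $\Gamma$ be a closed set with $\mathcal H^n(\Gamma\cap B(z,s))\approx s^n$ for all $z\in\Gamma$, $s>0$. Let $\nu$ be a finite measure on a bounded Borel set $X$, and let $h:X\to[\varepsilon,\infty)$ be bounded and Borel, with $\varepsilon>0$. Suppose that for $y\in X$,*
$$\operatorname{dist}(y,\Gamma)\le h(y),\qquad \nu(B(y,s))\le\theta s^n\quad(s>h(y)).$$
*Then there is a measure $\pi$ on $X\times\Gamma$ with first marginal $\nu$ and second marginal at most $C\theta\mathcal H^n|_\Gamma$, such that $|y-z|\le4h(y)$ for $\pi$-almost all $(y,z)$. Here $C$ depends only on $n$ and the regularity constant of $\Gamma$.*

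*Proof.* Partition $X$, up to a null set, into finitely many Borel sets $X_i$ of positive measure and diameter at most $\varepsilon$, such that $h_i\le h<2h_i$ on $X_i$ and $\varepsilon\le h_1\le h_2\le\cdots$. Choose $y_i\in X_i$ and let $B_i=\Gamma\cap B(y_i,3h_i)$. Then $\mathcal H^n(B_i)\gtrsim h_i^n$.

If $k\le i$ and $B_k\cap B_i\neq\varnothing$, then $X_k\subset B(y_i,7h_i)$. These $X_k$ therefore have total mass at most $C\theta\mathcal H^n(B_i)$. So we can choose successively disjoint Borel sets $Z_i\subset B_i$ with $\mathcal H^n(Z_i)=\nu(X_i)/(C\theta)$. Take
$$\pi=\sum_i\nu|_{X_i}\times\frac{\mathcal H^n|_{Z_i}}{\mathcal H^n(Z_i)}.\qquad∎$$

Now let $F:I_0\to\mathbb R^d$ be Lipschitz on a cube $I_0\subset\mathbb R^n$. Fix a smooth probability density $\rho$ supported inside the unit cube, and let $\rho_I$ be its rescaling to a dyadic subcube $I$ of $I_0$. Let $X_I$ be the mean of $DF$ on $I$; matrices carry the Hilbert–Schmidt norm. Let $A_I$ be the affine map with derivative $X_I$ and $\int(F-A_I)\rho_I=0$. Put
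$$e_I=|F-A_I|/\ell(I).$$

**Lemma 6.** *For every $K>0$,*
$$\sum_{I:\,|X_I|\le K}\int_I\min(K,e_I)^2\lesssim K\int_{I_0}|DF|.$$

*Proof.* Replacing $F$ by $F/K$, we may assume $K=1$. Let
$$\Phi(X)=\sqrt{1+|X|^2}-1\approx\min(|X|,|X|^2).$$
Let $M_k$ be the function equal to $X_I$ on each cube $I$ of generation $k$. On such a cube put $G_{I,i}=M_{k+i}-X_I$.

*Step 1: a martingale estimate.* This is a discrete form of Tanaka's local-time argument. For $|X|\le1$ and all $Z$,
$$\Phi(X+Z)-\Phi(X)-\nabla\Phi(X)\cdot Z\gtrsim\Phi(Z).$$
For $|Z|\le1$ this holds because $\Phi$ is uniformly convex on the ball of radius $2$. For $|Z|>1$ it follows by convexity along rays. Since $G_{I,i}$ has mean zero on $I$, we get
$$\int_I\Phi(G_{I,i})\lesssim\int_I\bigl(\Phi(M_{k+i})-\Phi(M_k)\bigr)\qquad\text{if }|X_I|\le1.$$
By Jensen's inequality the right side is nonnegative for every $I$. Also $0\le\int_{I_0}\Phi(M_k)\le\int_{I_0}|DF|$. Summing over all cubes and telescoping gives
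$$\sum_{|X_I|\le1}\int_I\Phi(G_{I,i})\lesssim i\int_{I_0}|DF|.\tag{6}$$

*Step 2: from $DF$ to $F$.* We claim that
$$\int_I\Phi(e_I)\lesssim\sum_{i\ge1}2^{-i/2}\int_I\Phi(G_{I,i}).\tag{7}$$
By scaling, take $I$ to be the unit cube, and put $u=F-A_I$. Integrating $u(y)-u(w)$ against $\rho(w)\,dw$ gives Sobolev's formula
$$u(y)=\int_I Du(z)\,\mathcal K(y,z)\,dz,\qquad \mathcal K(y,z)=(y-z)\int_1^\infty\rho(y+s(z-y))\,s^{n-1}ds.$$
Only $s\lesssim|y-z|^{-1}$ contributes. Hence $|\mathcal K|\lesssim|y-z|^{1-n}$ and $|\nabla_z\mathcal K|\lesssim|y-z|^{-n}$.

We have $Du=\sum_{i\ge1}(G_{I,i}-G_{I,i-1})$, with bounded almost everywhere convergence and $G_{I,0}=0$. The $i$-th term has mean zero on each dyadic cube $J$ of side $\delta=2^{1-i}$. If $\operatorname{dist}(y,J)\ge\delta$, subtract from $\mathcal K(y,\cdot)$ its value at the center of $J$. This leaves a kernel bounded by $C\delta|y-z|^{-n}$. On the other cubes $|y-z|\lesssim\delta$, and we keep $\mathcal K$. In both cases the kernel is at most $C\delta^{1/2}|y-z|^{1/2-n}$. Thus
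$$|u(y)|\lesssim\sum_{i\ge1}2^{-i/2}\int_I|y-z|^{1/2-n}|G_{I,i}(z)|\,dz.$$
The last kernel has bounded integral over $I$ in each variable. Jensen's inequality, the bound $\Phi(Ct)\lesssim\Phi(t)$ and integration in $y$ now give (7).

Since $\min(1,e_I)^2\lesssim\Phi(e_I)$, the lemma follows from (6) and (7). ∎

Define two numbers in $[0,1]$:
$$\omega_I=\frac1{|I|}\int_I\min(1,e_I)^2,\qquad m_I=\sup_{w\in\mathbb R^d}\frac{|\{z\in I:|F(z)-w|\le5\ell(I)\}|}{|I|}.$$

**Lemma 7.** $\displaystyle\sum_I m_I^2\,\omega_I\,|I|\lesssim\int_{I_0}|DF|.$

*Proof.* Given $I$, let $K$ be the least of $1,2,4,\dots$ with $|X_I|\le K$. Put
$$\Omega=\frac1{|I|}\int_I\min(K,e_I)^2\le K^2.$$
Then $\omega_I\le\min(1,\Omega)$. We claim that
$$m_I^2\omega_I\lesssim K^{-4/3}\Omega.\tag{8}$$

This is clear if $K=1$ or $\Omega=0$. Otherwise $|X_I|>K/2$, so $A_I$ has speed at least $cK$ in some coordinate direction. By Fubini's theorem, the set where $|A_I-w|\le(5+t)\ell(I)$ has relative measure at most $C(1+t)/K$ in $I$. For $0<t\le K$, the set where $e_I>t$ has relative measure at most $\Omega/t^2$. Taking $t=(K\Omega)^{1/3}\le K$ gives
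$$m_I\lesssim(1+\Omega^{1/3})K^{-2/3}.$$
Since $(1+\Omega^{2/3})\min(1,\Omega)\le2\Omega$, this proves (8).

By (8) and Lemma 6, the cubes with a given $K$ contribute at most $CK^{-1/3}\int_{I_0}|DF|$. Sum over $K$. ∎

## 4. Proof of Theorem 3 and the inequalities in Theorem 1

We first prove Theorem 3(a). Assume $0<\mathcal E(\mu)<\infty$. Extend $\psi$ to an $L$-Lipschitz map of $\mathbb R^d$ by Kirszbraun's theorem. For $x\in Y$,
$$Y\cap\psi^{-1}(B(\psi(x),r))\subset B(x,r).\tag{9}$$
Hence $\Theta(\sigma)\lesssim\Theta(\mu)$ and $j_\sigma(\psi(x),r)\le\theta_\mu(x,r)^2$. By Lemma 4 and (C1), it suffices to prove that
$$\int_{\mathcal G}j_\sigma(\psi(x),r)\,d\hat\mu(x,r)\lesssim L\,\theta_R^2\mu(R),\qquad \mathcal G=\mathcal G_R\cap\{r\ge\varepsilon\},\tag{10}$$
uniformly in $R\in\mathrm{Top}$ and $\varepsilon>0$. Assume $\mathcal G\neq\varnothing$, and write $\theta=\theta_R$ and $g=g_R$. The map $F=\psi\circ g$ is $CL$-Lipschitz.

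**Transport to $\mathbb R^n$.** For $y\in R$, put
$$h(y)=\inf\{|y-x|+C_1r:(x,r)\in\mathcal G\}.$$
By (5), $\operatorname{dist}(y,\Gamma_R)\le h(y)$. If $s>h(y)$, then $B(y,s)\subset B(x,2s)$ for some $(x,r)\in\mathcal G$ with $r\le s$. Therefore $\mu(R\cap B(y,s))\lesssim\theta s^n$.

Apply Lemma 5 and pull back by $g$. We obtain a measure $\pi$ on $R\times\mathbb R^n$ with first marginal $\mu|_R$ and second marginal at most $C\theta\,dz$. Almost everywhere it satisfies
$$|y-g(z)|\le4h(y),\qquad|\psi(y)-F(z)|\le4Lh(y).\tag{11}$$

**Localization.** Let $(x,r)\in\mathcal G$ and $y\in R\cap B(x,r)$. Then $h(y)\le(1+C_1)r$, and (11) gives $|g(z)-x|\le C_2r$ with $C_2=5+4C_1$.

By the standard one-third trick, there are $3^n$ dyadic grids in $\mathbb R^n$ such that every ball lies in a cube of comparable size from one of them. So there is a grid cube $I$ with
$$g^{-1}(B(x,C_2r))\subset I,\qquad C_2r\le\ell(I)\le Cr.$$
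When these conditions hold, we say that $(x,r)$ *belongs to* $I$. All cubes that occur are dyadic subcubes of boundedly many grid cubes of side comparable to $\ell_R$.

Let $\pi_I$ be the restriction of $\pi$ to $\{z\in I,\ h(y)\le\ell(I)\}$. Let $\sigma_I$ be its image under $(y,z)\mapsto\psi(y)$. If $(x,r)$ belongs to $I$, then $\sigma=\sigma_I$ on $B(\psi(x),r)$, by (5) and (9). Put
$$D_I=\sup_w\frac{\sigma_I(B(w,\ell(I)))}{|I|},\qquad f_I(y,z)=\min\Bigl(1,\frac{|\psi(y)-A_I(z)|}{\ell(I)}\Bigr).$$
For $(x,r)$ belonging to $I$, we have $\theta_\sigma(\psi(x),r)\lesssim D_I$ and
$$\beta_\sigma(\psi(x),r)^2\lesssim\frac1{|I|}\int_{|\psi(y)-\psi(x)|\le r}f_I^2\,d\pi_I.\tag{12}$$

To prove (12), take an $n$-plane $P\supset A_I(\mathbb R^n)$. If $\operatorname{dist}(\psi(x),P)\le2r$, then on the domain of integration
$$\operatorname{dist}(\psi(y),P)\le\min(3r,|\psi(y)-A_I(z)|)\lesssim rf_I.$$
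Otherwise $f_I\gtrsim1$ there, and (12) follows from $\beta_\sigma^2\le\theta_\sigma$.

Fix $y$ and $r$. The points $x$ such that $(x,r)$ belongs to $I$ and $|\psi(x)-\psi(y)|\le r$ have $\mu$-measure at most $\sigma_I(B(\psi(y),r))\le D_I|I|$. Since $r\approx\ell(I)$, Fubini's theorem shows that the pairs belonging to $I$ contribute to (10) at most
$$CD_I^2\int f_I^2\,d\pi_I.\tag{13}$$

**Summation.** Put
$$p_I=\frac1{\theta|I|}\int\min\Bigl(1,\frac{Lh(y)}{\ell(I)}\Bigr)^2d\pi_I\lesssim1.$$
By (11) and the bound on the second marginal,
$$\int f_I^2\,d\pi_I\lesssim\theta|I|(p_I+\omega_I).$$
The part of $\pi_I$ where $Lh(y)>\ell(I)$ has mass at most $\theta p_I|I|$. On the remaining part, $|\psi(y)-w|\le\ell(I)$ implies $|F(z)-w|\le5\ell(I)$. Hence $D_I\lesssim\theta(p_I+m_I)$.

Since $p_I$, $m_I$ and $\omega_I$ are bounded, (13) is at most
$$C\theta^3|I|\,(p_I+m_I^2\omega_I).$$
Summing first over dyadic side lengths $\ell$,
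$$\theta^3\sum_Ip_I|I|\lesssim\theta^2\int_R\sum_{\ell\ge h(y)}\min\Bigl(1,\frac{Lh(y)}\ell\Bigr)^2d\mu(y)\lesssim\log(2L)\,\theta^2\mu(R).$$
By Lemma 7,
$$\theta^3\sum_Im_I^2\omega_I|I|\lesssim L\theta^3\ell_R^n=L\theta^2\mu(R).$$
This proves (10), and with it Theorem 3(a).

Part (b) follows from (1), by applying (a) to the restrictions of $\mu$ to compact sets. The lower bound in Theorem 1 follows from (a) and (4) with $\psi=\varphi/a$ and $L=b/a$, because $\operatorname{Cap}(aE)=a^n\operatorname{Cap}(E)$. The upper bound is the lower bound applied to $\varphi^{-1}$. ∎

## 5. Regular maps

Without injectivity, different parts of $\mu$ can overlap in the image. We handle this with a packing lemma in the target space.

For a finite measure $\sigma$ and a dyadic cube $S$ in a Euclidean space, put
$$q(S)=\inf_P\int_{3S}\frac{\operatorname{dist}(y,P)^2}{\ell(S)^2}\,d\sigma(y).$$
We use two classical theorems.

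- **Jones [J].** Let $\Gamma\subset\mathbb R^2$ be a rectifiable curve, and let $w_S$ be the width of the thinnest strip containing $\Gamma\cap15S$. Then $\sum_Sw_S^2/\ell(S)\lesssim\mathcal H^1(\Gamma)$.
- **David–Semmes [DS].** The image $\Gamma$ of a regular map defined on $\mathbb R^n$ is Ahlfors regular and uniformly rectifiable. In particular, for each fixed $\lambda\ge1$ and every cube $T$,
$$\sum_{S\subset T}\inf_P\int_{\Gamma\cap\lambda S}\frac{\operatorname{dist}(z,P)^2}{\ell(S)^2}\,d\mathcal H^n(z)\lesssim\ell(T)^n.\tag{14}$$
The constants depend only on $\lambda$, the dimensions and the regularity constants.

**Lemma 8.** *Let $\mathcal S$ be a finite family of dyadic cubes such that $5S\cap\Gamma\ne\varnothing$ and $\sigma(21S)\le\theta\ell(S)^n$ for all $S\in\mathcal S$. Put $v(\mathcal S)=\mathcal H^n(\Gamma\cap\bigcup_{\mathcal S}7S)$.*

(a) *If $n=1$ and $\Gamma\subset\mathbb R^2$ is a rectifiable curve of diameter at least $\max_{\mathcal S}\ell(S)$, then $\sum_{\mathcal S}q(S)\le C\theta\mathcal H^1(\Gamma)$, with $C$ absolute.*

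(b) *If $\Gamma$ is a regular image of $\mathbb R^n$, then $\sum_{\mathcal S}q(S)\le C\theta v(\mathcal S)$, with $C$ depending on the dimensions and the regularity constants.*

*Proof.* Select cubes $T_i\in\mathcal S$ greedily, in order of decreasing size, so that the cubes $7T_i$ are disjoint. Every $7S$ lies in some $21T_i$. In both cases $\mathcal H^n(\Gamma\cap7T_i)\gtrsim\ell(T_i)^n$. Therefore the restriction $\nu$ of $\sigma$ to $\bigcup_{\mathcal S}3S$ satisfies
$$\|\nu\|\le\theta\sum_i\ell(T_i)^n\lesssim\theta v(\mathcal S).\tag{15}$$
Also, if a Borel function $h\ge0$ satisfies $h\lesssim\ell(S)$ on $3S$ for all $S$ in a subfamily, then summing a geometric series over that subfamily gives
$$\sum_S\int_{3S}\frac{h^2}{\ell(S)^2}\,d\nu\lesssim\|\nu\|.\tag{16}$$

(a) For $y\in3S$, a nearest point of $\Gamma$ lies in $15S$. Hence
$$q(S)\lesssim\int_{3S}\frac{\operatorname{dist}(y,\Gamma)^2}{\ell(S)^2}\,d\nu+\theta\,\frac{w_S^2}{\ell(S)}.$$
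Sum using (15), (16) and Jones's theorem.

(b) Call $B(y,s)$ *heavy* if $\nu(B(y,s))>H\theta s^n$, where $H$ is a large constant. Let $r_*(y)$ be the supremum of the radii of heavy balls centered at $y$, or $0$ if there are none. This function is bounded and lower semicontinuous. Let $\mathcal S'$ consist of the $S\in\mathcal S$ such that $r_*(y)>\ell(S)$ for some $y\in3S$.

For $S\in\mathcal S'$, the cube $7S$ lies in a fixed dilate of a heavy ball. The $5r$-covering lemma, the upper regularity of $\Gamma$ and (15) give
$$v(\mathcal S')\le\frac{C\|\nu\|}{H\theta}\le\frac12v(\mathcal S),$$
once $H$ is fixed large enough.

Apply Lemma 5 to $\nu$, with $H\theta$ in place of $\theta$ and
$$h(y)=\max\Bigl(r_*(y),\ \operatorname{dist}(y,\Gamma),\ \min_{\mathcal S}\ell(S)\Bigr).$$
For $S\in\mathcal S\setminus\mathcal S'$ we have $h\lesssim\ell(S)$ on $3S$. Since $\operatorname{dist}(y,P)\le4h(y)+\operatorname{dist}(z,P)$ for $\pi$-almost all $(y,z)$,
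$$q(S)\lesssim\int_{3S}\frac{h^2}{\ell(S)^2}\,d\nu+H\theta\inf_P\int_{\Gamma\cap CS}\frac{\operatorname{dist}(z,P)^2}{\ell(S)^2}\,d\mathcal H^n(z).$$
By (15), (16), and (14) for the cubes $21T_i$, we get $\sum_{\mathcal S\setminus\mathcal S'}q(S)\lesssim\theta v(\mathcal S)$. Repeat the argument with $\mathcal S'$ in place of $\mathcal S$, and sum the resulting geometric series. ∎

To apply part (b) we need an extension lemma, in the spirit of the constructions in [DS].

**Lemma 9.** *Let $Y\subset\mathbb R^d$ be compact and $\psi:Y\to\mathbb R^d$ be $(L,N)$-regular. There is a regular map $\Psi:\mathbb R^d\to\mathbb R^{d'}$ with $\Psi=(\psi,0)$ on $Y$. Here $d'$ depends only on $d$, and the regularity constants depend only on $d,L,N$.*

*Proof.* Extend $\psi$ by Kirszbraun's theorem. For each Whitney cube $U$ of $\mathbb R^d\setminus Y$, with center $x_U$, take a standard cutoff $\phi_U$ equal to $1$ on $U$ and supported in $\frac98U$. Color the cubes with boundedly many colors so that supports of the same color are disjoint. For each color $c$, the map
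$$u_c(x)=\sum_{U\text{ of color }c}\phi_U(x)(x-x_U)$$
is $C$-Lipschitz and vanishes on $Y$. Put $\Psi=(\psi,\operatorname{dist}(\cdot,Y),(u_c)_c)$.

Let $A=\Psi^{-1}(B(w,r))$ be nonempty, and put $t=\max(r,\sup_A\operatorname{dist}(\cdot,Y))$. Nearest points in $Y$ to points of $A$ are sent by $\psi$ into one ball of radius $(L+1)t$. So $A$ is covered by $N$ balls of radius $(L+2)t$. This suffices if $t\le4r$.

Otherwise $\operatorname{dist}(\cdot,Y)\in[t/2,t]$ on $A$, so $A$ meets boundedly many Whitney cubes $U$. On each of them some $u_c$ is a translation, so $\operatorname{diam}(A\cap U)\le2r$. ∎

### Proof of Theorem 2(a) and the upper bound in (b)

Let $d=n+1$, let $\mu$ be supported on $E$ with $0<\mathcal E(\mu)<\infty$, and put $\sigma=\psi_\sharp\mu$. Then $\Theta(\sigma)\le N\Theta(\mu)$. By (4), it remains to estimate $W(\sigma)$.

If $n=1$, extend $\psi$ by Kirszbraun's theorem. If $n\ge2$, replace $\psi$ by the map of Lemma 9. This does not change $W(\sigma)$, since projecting a plane onto $\mathbb R^d$ does not increase its distance from points of $\mathbb R^d$. Let $d'$ be the dimension of the target in either case.

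**Reduction to doubling cubes.** Put $\lambda=22\sqrt{d'}$. We always have $\beta_\sigma(w,r)^2\le\lambda^{n+2}\beta_\sigma(w,\lambda r)^2$. Hence $j_\sigma(w,r)\le\frac12j_\sigma(w,\lambda r)$ unless
$$\sigma(B(w,\lambda r))\le2\lambda^{2n+2}\sigma(B(w,r)).\tag{17}$$
Integrate over $r>\varepsilon$, where the integral is finite, absorb, and let $\varepsilon\to0$. Thus $W(\sigma)$ is at most twice the integral of $j_\sigma$ over the pairs satisfying (17).

If $w\in S$ and $\ell(S)/2\le r<\ell(S)$, then $B(w,r)\subset3S\subset21S\subset B(w,\lambda r)$. Consequently
$$W(\sigma)\lesssim\sum_{S:\ \sigma(21S)\le C\sigma(3S)}\vartheta(S)^2q(S),\qquad\vartheta(S)=\frac{\sigma(3S)}{\ell(S)^n}.\tag{18}$$

**Assigning cubes to trees.** Partition $Y\cap\psi^{-1}(3S)$ into at most $CN$ Borel sets of diameter at most $\ell(S)$. Let $Y_S$ be the union of those with mass at least $\sigma(3S)/(2CN)$. Then $\mu(Y_S)\ge\sigma(3S)/2$. The sets $V_S=Y_S\times[\ell(S),2\ell(S))$ have bounded overlap, and
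$$q(S)\lesssim\sigma(3S)\lesssim\hat\mu(V_S),\qquad \vartheta(S)\lesssim N\theta_\mu(x,r)\quad\text{for }(x,r)\in V_S.\tag{19}$$

Let
$$\mathcal G_R'=\{(x,r)\in\mathcal G_R:2L\operatorname{dist}(x,\Gamma_R)\le r\}.$$
By (5), $\hat\mu(\mathcal G_R\setminus\mathcal G_R')\lesssim\log(2L)\mu(R)$, and $\theta_\mu\lesssim\theta_R$ on $\mathcal G_R$. By (19), Lemma 4 and (C1), the cubes in (18) whose $V_S$ meets no $\mathcal G_R'$ contribute at most $CN^2\log(2L)\mathcal E(\mu)$.

Let $\mathcal S_R$ consist of the cubes in (18) whose $V_S$ meets $\mathcal G_R'$. Each of them satisfies
$$\ell(S)\le\ell_R,\qquad\sigma(21S)\lesssim N\theta_R\ell(S)^n,\qquad5S\cap\psi(g_R(J_R))\ne\varnothing.$$
Here $J_R\subset\mathbb R^n$ is a closed cube of side $C\ell_R$ containing all $z$ with $\operatorname{dist}(g_R(z),R)\le\ell_R$.

If $n=1$, then $\psi(g_R(J_R))$ is a curve of length at most $CL\ell_R$. Attach to it a segment of length $\ell_R$, and apply Lemma 8(a) to finite subfamilies of $\mathcal S_R$. This gives
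$$\sum_{\mathcal S_R}\vartheta(S)^2q(S)\lesssim(N\theta_R)^3L\ell_R=N^3L\,\theta_R^2\mu(R).$$

If $n\ge2$, apply Lemma 8(b) with $\Gamma=\psi(g_R(\mathbb R^n))$. All the cubes $7S$ lie in a ball of radius $C(n,L,N)\ell_R$. So the same sum is at most $C(n,L,N)\theta_R^2\mu(R)$.

Summing by (C1), we obtain $\mathcal E(\sigma)\lesssim N^3L\,\mathcal E(\mu)$ for $n=1$, and $\mathcal E(\sigma)\le C(n,L,N)\mathcal E(\mu)$ in general. Now apply (4). ∎

### Proof of Theorem 2(c)

Suppose a compact set $E$ has volume $t^{n+1}>0$. The measure $\mu=t^{-1}dx|_E$ has mass $t^n$ and satisfies $\theta_\mu(x,r)\lesssim\min(r/t,(t/r)^n)$. By (2),
$$\operatorname{Cap}(E)\gtrsim|E|^{n/(n+1)}.$$

Let $\psi$ be $L$-Lipschitz, and let $x_1,\dots,x_k$ be $r$-separated points of $\psi^{-1}(B(w,r))$. The set $E=\bigcup_i\overline B(x_i,r/3)$ is mapped into $B(w,(1+L)r)$. Therefore
$$k^{n/(n+1)}r^n\lesssim\operatorname{Cap}(E)\lesssim C_0(1+L)^nr^n.$$
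So $k$ is bounded, and a maximal $r$-separated set gives the required cover. ∎

## 6. Sharpness

The example is a higher-dimensional, capacitary version of David's use of the Garnett set in [D].

Put $\lambda=2^{n+1}$. For $p\in\{0,\dots,\lambda-1\}^n$, let $\eta(p)=\sum_{i=1}^n2^i(p_i\bmod2)$. Consider the $\lambda^n$ subcubes
$$\lambda^{-1}\bigl((p,\eta(p))+[0,1]^{n+1}\bigr)$$
of the unit cube. They are pairwise disjoint, because two distinct vectors $(p,\eta(p))$ differ by at least $2$ in some coordinate. Their vertical projections tile $[0,1]^n$. Iterate this construction $M$ times to obtain a union $E_M$ of $\lambda^{nM}$ cubes.

**The set $E_M$ has small capacity.** Consider stage $nM$ of the corner Cantor set in $\mathbb R^{n+1}$ with ratio $2^{-(n+1)/n}$. Its capacity $\kappa$ is comparable to $M^{-1/2}$, by Mateu and Tolsa [MT]. This set also arises from $M$ iterations of a rule that replaces a cube by $\lambda^n$ disjoint closed subcubes of ratio $1/\lambda$.

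In both constructions, points first separated in generation $k$ are at distance comparable to $\lambda^{-k}$. Translating corresponding final cubes onto each other is therefore $C$-bilipschitz. By Theorem 1, and since $\operatorname{Cap}\lesssim\kappa$ by (2),
$$\operatorname{Cap}(E_M)\lesssim M^{-1/2}.\tag{20}$$

**A flattened copy has large capacity.** Given $\Lambda\ge1$, let $M=\lceil\Lambda\rceil$. Let $E$ be the image of $E_M$ under $(x',x_{n+1})\mapsto(x',x_{n+1}/\Lambda)$, and let $\tau$ be normalized Lebesgue measure on $E$. It projects to Lebesgue measure on $[0,1]^n$, so $\Theta(\tau)\lesssim1$. It also satisfies (3).

For $x\in E$ and $r>0$, let $k\le M$ be the largest generation in which $B(x',r)$ meets only one closed $\lambda$-adic subcube of $[0,1]^n$. Using the horizontal plane through $x$, we get
$$j_\tau(x,r)\lesssim\min\bigl(1,(\Lambda\lambda^kr)^{-2}\bigr).$$
If $k<M$, then $x'$ is within distance $r$ of the grid of generation $k+1$. Such points have measure at most $C\lambda^kr$. So each $k<M$ contributes to $W(\tau)$ at most
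$$C\int_0^\infty\lambda^kr\,\min\bigl(1,(\Lambda\lambda^kr)^{-2}\bigr)\frac{dr}r=\frac{2C}\Lambda.$$
For $k=M$, put $t=\lambda^{-M}/\Lambda$. We have $j_\tau\lesssim(t/r)^2$, and also $j_\tau\le\theta_\tau^2\lesssim(r/t)^2$. These pairs contribute $O(1)$.

Thus $\mathcal E(\tau)\lesssim1+M/\Lambda\lesssim1$, and (2) gives $\operatorname{Cap}(E)\gtrsim1$.

**Conclusion.** Take $\Lambda=b/a$ and $\varphi=\operatorname{diag}(a,\dots,a,b)$. Then $\varphi(E)=aE_M$, so by (20),
$$\operatorname{Cap}(\varphi(E))\lesssim a^n\sqrt{a/b}\,\operatorname{Cap}(E).$$
The lower bound in Theorem 1 is therefore sharp, and the inverse maps show that the upper bound is sharp. By (1) and (2), the powers of $L$ in Theorem 3 are also optimal when $d=n+1$.

For $n=1$, take $a=1/N$ and $b=L$. Then $\varphi$ is $(L,CN)$-regular and
$$\operatorname{Cap}(E)\gtrsim N^{3/2}L^{1/2}\operatorname{Cap}(\varphi(E)).$$
For $N=1$ the map is $(L,1)$-regular. Adjusting $N$ by a constant factor completes the proof of Theorem 2(b). ∎

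**Remark.** The inequality in Theorem 2(a) cannot be reversed. Vertical projection is regular on $\bigcap_ME_M$. This set has $\kappa=0$ by (20), while its image $[0,1]^n\times\{0\}$ has $\kappa>0$.
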